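\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\les}{\lesssim}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newcommand{\dd}{\mathsf d}
\newcommand{\rr}{\mathfrak r}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\bL}{\mathbf L}

\begin{document}

\title[Implosion from small critical data]{Implosion from small critical data for the compressible Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
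We prove finite-time blow-up from arbitrarily small critical data for the three-dimensional barotropic compressible Navier--Stokes equations. The adiabatic exponent may be $5/3$, $7/5$, or almost any number in $(1,1+2/\sqrt3)$. The gas is initially at rest, and its density differs from $1$ by a smooth compactly supported function that is as small as we wish in $\dot B^{3/2}_{2,1}$ and in any given $C^N$. Hence the additional low-frequency assumption in the global theory in $\dot B^{3/p}_{p,1}\times\dot B^{3/p-1}_{p,1}$ cannot be dropped for any $p\ge2$. The main step is the construction of a shock-free Euler flow that joins a nearly constant state to a self-similar implosion. It rests on a new invariant region for the radial Euler equations, solved with the mass as evolution variable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For an incompressible viscous fluid, smallness of the data in a suitable scaling-critical norm gives a global smooth solution. In a compressible gas, long waves are sound waves. Viscosity acts on them slowly, and they have time to steepen and to focus. We show that this is enough to turn a small critical perturbation of a gas at rest into a singularity.

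\subsection{Compressible Navier--Stokes equations}
We study the Cauchy problem on $\R^3$
\begin{equation}\label{CNS}
\left\{\begin{aligned}
&\partial_t\rho+\Div(\rho u)=0,\\
&\partial_t(\rho u)+\Div(\rho u\otimes u)-\mu\Delta u-(\mu+\lambda)\nabla\Div u+\nabla(\rho^\gamma/\gamma)=0,\\
&(\rho,u)|_{t=0}=(1+a_0,u_0),
\end{aligned}\right.
\end{equation}
with constants $\mu>0$, $2\mu+\lambda>0$ and $1<\gamma<3$. Put
\[
\alpha=\tfrac{\gamma-1}2,\qquad \ell=1/\alpha>1,\qquad c=\rho^\alpha,\qquad \sigma=\ell c,\qquad V=(\sigma,u).
\]
Radial vector fields are curl-free. For radial solutions, \eqref{CNS} therefore becomes, with $\nu=2\mu+\lambda$,
\begin{equation}\label{NS}
\partial_tV+B(V,V)=(0,\nu\rho^{-1}\Delta u),
\end{equation}
where, for $v=(v_\sigma,v_u)$,
\[
B(V,v)=\big(u\cdot\nabla v_\sigma+\alpha\sigma\Div v_u,\ u\cdot\nabla v_u+\alpha\sigma\nabla v_\sigma\big).
\]
The equilibrium is $V=(\ell,0)$, and $\nu=0$ gives the Euler equations. If $V$ solves \eqref{NS}, then
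\begin{equation}\label{scaling}
V(\varsigma t,\varsigma x)\quad\text{solves \eqref{NS} with viscosity }\nu/\varsigma .
\end{equation}
We use the classical local theory, see \cite{MN}. Data in $(\ell,0)+H^\infty$ with $\inf\sigma>0$ generate a unique smooth solution, which depends continuously on them. It can be continued while $\sigma$ is bounded below and $V-(\ell,0)$ is bounded in $H^K$ for a fixed $K\ge4$.

\subsection{Self-similar implosion}
We call $\gamma$ \emph{admissible} if there are a number $\Lambda=1+\beta$ with
\begin{equation}\label{range}
\frac1{\ell+1}<\beta<\frac2{(1+\sqrt\ell)^2}
\end{equation}
and a smooth radial pair $(S,U)$ on $\R^3$ with the following properties. The function
\[
V_*(t,x)=\Lambda^{-1}|t|^{-\beta/\Lambda}(S,U)\big(x/|t|^{1/\Lambda}\big),\qquad t<0,
\]
solves the Euler equations, and for all $j\geq 0$ and some $\eta\in(0,1)$,
\begin{equation}\label{profile}
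S\gtrsim\langle z\rangle^{-\beta},\qquad |\nabla^j(S,U)|\les_j\langle z\rangle^{-\beta-j},\qquad 1+U'-\alpha|S'|\ge\eta .
\end{equation}
Here primes are radial derivatives. The lower bound in \eqref{range} says that
\[
\delta:=(\ell+1)\beta-1>0,
\]
which makes viscosity a lower-order effect at the singularity. The upper bound gives $\delta<1$ and $\beta<1$.

Such profiles were discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1}, whose work shows that almost every $\gamma\in(1,1+2/\sqrt3)$ is admissible. The value $\gamma=7/5$ is admissible by Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCG}. For both families, the properties above are collected in \cite[Section 1.3]{CGSS}, where $\Lambda$ is called $r$ and is restricted to a subinterval of \eqref{range}. The value $\gamma=5/3$ is admissible by Shao, Wang, Wei and Zhang \cite[Theorem 1.1]{SWWZ}. These existence results are the only facts about implosion that we quote.

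The profiles were used in \cite{MRRS2,BCG,CGSS,SWWZ} to construct singular Navier--Stokes flows; see \cite{GH} for the heat-conducting system. In these works the data are already close to a concentrated copy of the profile, so they are far from equilibrium.

\subsection{Main results and strategy of proof}
The critical spaces for $(a_0,u_0)$ are
\[
\X_p=\dot B^{3/p}_{p,1}\times\dot B^{3/p-1}_{p,1}.
\]
Local existence and uniqueness hold in $\X_p$ for $p<6$ \cite{D14}, and the problem is ill-posed for $p\ge6$ \cite{CMZ15,IO}. The global theorems ask for more than smallness in $\X_p$. Matsumura and Nishida \cite{MN} work in $H^3$. Danchin \cite{D00} takes $p=2$ and requires $a_0$ to be small in $\dot B^{1/2}_{2,1}$ as well. The $L^p$ results \cite{CD,CMZ10,Ha} keep this norm for the low frequencies. Guo, Song and Yang \cite{GSY} reached all $p<6$ by measuring the low frequencies of density and momentum in $\dot B^{7/q-3}_{q,1}$. Chen and Guo \cite{CG} used local smoothing for the wave equation to treat higher dimensions. In dimension three their low-frequency index is just below $\frac9{2q}-2$.

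Both \cite{GSY} and \cite{CG} remark that some extra low-frequency condition appears to be needed. We prove that it is: without one, the solution need not exist globally.

The dilation \eqref{scaling} preserves the critical norm of $a_0$, but multiplies that of $u_0$ by $1/\varsigma$. So we may make the viscosity as small as we like, provided that $u_0$ vanishes exactly. The task is then to find an Euler flow that starts at rest with small critical norm and ends in the implosion $V_*$, with no shock on the way. This is not a perturbative problem, since the flow passes from small to infinite amplitude. Moreover, implosions are known to be unstable to shock formation \cite{CRS}.

We reverse time and prescribe the density at the centre. It is that of $V_*$ at first, and constant later. We then solve the Euler equations outwards, with the enclosed mass as evolution variable. In this direction the linearized equations obey a maximum principle, as long as two one-sided gradient bounds hold. The scaling symmetry propagates one of them. The other comes from an explicit barrier (Lemma \ref{barrier}). The outcome is a global smooth flow whose outgoing wave is a rarefaction. The critical norm is conserved by linear acoustics, but the nonlinear spreading of this wave makes it decay like a negative power of $\log t$. A reflection at a late time brings the gas to rest. Finally we add viscosity, and show that the finitely many unstable modes can be adjusted through the initial density alone.

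Several ingredients have precedents. Exchanging the roles of space and time is a standard device in control theory \cite{LR}. Invariant regions for radial gradients were used for supersonic expanding waves in \cite{CEHS}. The Riccati variables of Lemma \ref{lax} go back to Lax \cite{Lax}. Logarithmically enhanced dispersion of small rarefactive flows was proved in \cite{ASY}. Our viscous argument follows the scheme of \cite{MRRS2,BCG,CGSS}. We give it in full, because we need it for a different family of data.

\begin{theorem}\label{main}
Let $\gamma$ be admissible, for example $\gamma=5/3$ or $\gamma=7/5$. Let $\mu>0$ and $2\mu+\lambda>0$. For every $\varepsilon>0$ and every integer $N\ge2$ there is a radial $a_0\in C_c^\infty(\R^3)$ with
\[
\|a_0\|_{\dot B^{3/2}_{2,1}}+\|a_0\|_{\dot H^N}+\|a_0\|_{W^{N,\infty}}\le\varepsilon
\]
such that the smooth solution of \eqref{CNS} with $u_0=0$ has a finite lifespan $T_*$. Its density is bounded below by a positive constant on $[0,T_*)\times\R^3$, and as $t\uparrow T_*$,
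\[
\rho(t,0)\sim(T_*-t)^{-\ell\beta/\Lambda},\qquad \|u(t)\|_{L^\infty}\sim(T_*-t)^{-\beta/\Lambda}.
\]
In particular, for every $2\le p\le\infty$, every neighbourhood of $0$ in $\X_p$ contains smooth compactly supported data that blow up in finite time.
\end{theorem}

\begin{remark}
For $2\le p<6$ the blow-up occurs in a class where local existence and uniqueness hold. It is thus of a different nature from the ill-posedness in \cite{CMZ15,IO}. Proposition \ref{euler} and \eqref{scaling} give the same theorem for the Euler equations. We make no claim for $p<2$ or for other dimensions, and we do not identify the weakest sufficient low-frequency condition.
\end{remark}

\medskip
\noindent{\bf Notations and definitions.}

$\bullet$ We write $f\les g$ for $f\le Cg$, and $f\sim g$ if also $g\les f$. The letter $c_0$ denotes small positive constants, while $c$ is always the sound speed.

$\bullet$ $r=|x|$. A radial vector field $u(r)x/r$ is identified with $u(r)$. The \emph{axis} is $\{r=0\}$.

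$\bullet$ For Besov spaces we refer to \cite{BCD}. We use the embeddings $\dot B^{3/2}_{2,1}\subset\dot B^{3/p}_{p,1}\subset L^\infty$ for $p\geq 2$, the composition estimate in $\dot B^{3/2}_{2,1}$, and
\begin{equation}\label{interp}
\|f\|_{\dot B^{1/2}_{2,1}}\les\|f\|_{L^2}^{1/2}\|\nabla f\|_{L^2}^{1/2}.
\end{equation}

\section{Sideways estimates for the radial Euler equations}

The goal of this section is the following result.

\begin{proposition}\label{euler}
Let $\gamma$ be admissible. For every large $T$ there is a smooth radial Euler solution $\bar V$ on $([-T,0]\times\R^3)\setminus\{(0,0)\}$, with $\bar\sigma>0$, such that:
\begin{enumerate}
\item $\bar V=V_*$ near $(0,0)$;
\item $\bar V=(\ell,0)$ near $(-T,0)$ and for all large $|x|$;
\item $\bar u(-T)=0$ and $\|\bar\rho(-T)-1\|_{\dot B^{3/2}_{2,1}}\le C(\log T)^{-1/4}$, with $C$ independent of $T$.
\end{enumerate}
\end{proposition}

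In the rest of this section we reverse time, $(t,u)\mapsto(-t,-u)$. Thus $V_*$ is an expanding flow defined for $t>0$.

\subsection{An invariant region}
Put $k=(\ell+1)/2>1$. By \eqref{range}, $k\beta<1$. Let
\[
w=\sigma+u,\quad y=\sigma-u,\quad \lambda_\pm=u\pm c,\quad L_\pm=\pm(\partial_t+\lambda_\pm\partial_r),\quad \pp=rw_r,\quad \qq=ry_r .
\]
The radial Euler equations read
\begin{equation}\label{RI}
L_+w=-F,\qquad L_-y=F,\qquad F=2cu/r .
\end{equation}
The mass $m=\int_0^r\rho\,s^2ds$ satisfies $L_\pm m=\rho cr^2>0$. We always orient characteristics by $L_\pm$, that is, by increasing mass. In particular, $L_-$ runs backwards in time.

The linearization of \eqref{RI} is
\begin{equation}\label{lin}
L_+\dot w=-\alpha\Big(kw_r+\frac wr\Big)\dot w+P\dot y,\qquad
L_-\dot y=-\alpha\Big(ky_r+\frac yr\Big)\dot y+Q\dot w,
\end{equation}
where
\[
rP=\alpha\big((k-1)\pp+y\big),\qquad rQ=\alpha\big((k-1)\qq+w\big).
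\]
Time translation and the two scalings of the Euler equations give three solutions of \eqref{lin}:
\[
(w_t,y_t),\qquad (w-\pp,\,y-\qq),\qquad (X,Y):=(\Lambda t\partial_t+r\partial_r+\beta)(w,y).
\]
The last one vanishes for $V_*$. By \eqref{RI},
\begin{equation}\label{XY}
X=(r-\Lambda t\lambda_+)w_r-\Lambda tF+\beta w,\qquad Y=(r-\Lambda t\lambda_-)y_r-\Lambda tF+\beta y .
\end{equation}

Where $P,Q\ge0$, the system \eqref{lin} has a \emph{maximum principle}. If $\dot w\ge0$ where the $L_+$ characteristics enter a region, and $\dot y\ge0$ where the $L_-$ characteristics enter, then $\dot w,\dot y\ge0$ in the region. Away from the axis this follows from Picard iteration along characteristics. Near the axis, add a small multiple of $(w-\pp,y-\qq)$, which is positive there. By \eqref{lin}, a solution with strictly positive entering values has no first zero.

Define
\[
\dd=y+ku,\qquad \Phi=\frac{uy}{\dd},\qquad Z=\pp+\Phi .
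\]

\begin{lemma}\label{barrier}
Consider a smooth solution of \eqref{RI} with $u\ge0$ and $y>0$.
\begin{enumerate}
\item If $Z\ge0$, then $rP\ge\alpha y/k$ and $-rw_t\ge\alpha uy^2/\dd$.
\item If $\qq\ge-\beta y$, then $rQ\ge\alpha\beta y$ and
\[
rL_+Z\ge\mathcal BZ+\alpha uy^3/\dd^2,\qquad \mathcal B=\alpha\big[k(\Phi-\pp)+(k-1)(2u+\qq)\big].
\]
\end{enumerate}
Near the axis, $Z$ and $\mathcal B$ are $O(r)$.
\end{lemma}

\begin{proof}
Note that $\sigma=y+u$, $w=y+2u$ and $\lambda_+=\alpha(y+2ku)$. If $\pp\ge-\Phi$, then $rP\ge\alpha y(y+u)/\dd\geq\alpha y/k$ and
\[
-rw_t=\lambda_+\pp+2\alpha u\sigma\ge\alpha u\Big(2y-\frac{y(y+2ku)}\dd\Big)=\frac{\alpha uy^2}\dd .
\]
This proves (1). The bound for $Q$ follows from $w\ge y$ and $k\beta<1$. Differentiating \eqref{RI} gives
\begin{equation}\label{peq}
rL_+\pp=\alpha\big[-k\pp^2+2(k-1)u\pp+2u\sigma+\big((k-1)\pp+y\big)\qq\big].
\end{equation}
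Also $rL_+y=2\alpha\sigma(\qq-u)$ and $rL_+u=-\alpha\sigma\qq$, so
\[
rL_+\Phi=\alpha\sigma\dd^{-2}\big[-y^2\qq+2ku^2(\qq-u)\big].
\]
Add these identities and substitute $\pp=Z-\Phi$. The result is
\[
rL_+Z-\mathcal BZ=\frac{\alpha u}{\dd^2}\Big[2y^3+(k+4)uy^2+4ku^2y+2k(k-1)u^3+k\qq(y+u)(y+2u)\Big].
\]
Since $k\qq\ge-y$, the last term in the bracket is at least $-y^3-3uy^2-2u^2y$. Hence the bracket is at least $y^3$.
\end{proof}

Upper bounds for the gradients will come from Riccati equations. For $w,y>0$ put
\begin{gather*}
\Psi(w,y)=\frac12\int_y^w\Big(\frac{w+s}2\Big)^{-k}s\,ds,\qquad A=\alpha k\sigma^{k-1},\\
\zeta_+=\sigma^{1-k}\pp+\Psi(w,y),\qquad \zeta_-=\sigma^{1-k}\qq+\Psi(y,w).
\end{gather*}

\begin{lemma}\label{lax}
There are smooth functions $g^\pm_1,g_2^\pm$ of $(w,y)\in(0,\infty)^2$ such that
\begin{equation}\label{ric}
rL_\pm\zeta_\pm=-A\zeta_\pm^2+u\,(g_1^\pm\zeta_\pm+g_2^\pm).
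\end{equation}
\end{lemma}

\begin{proof}
From \eqref{peq} and $rL_+\sigma=\alpha\sigma(\qq-2u)$ we get
\begin{align*}
rL_+(\sigma^{1-k}\pp)&=\alpha\sigma^{1-k}\big[-k\pp^2+4(k-1)u\pp+2u\sigma+y\qq\big],\\
rL_+\Psi&=-\alpha\sigma^{1-k}y\qq-2\alpha\sigma u(\Psi_w+\Psi_y).
\end{align*}
The terms with $\qq$ cancel, and $\Psi$ is $u$ times a smooth function. This proves the formula for $\zeta_+$. Time reversal exchanges $(w,L_+)$ with $(y,L_-)$ and gives the other one.
\end{proof}

\subsection{Estimates for the self-similar solution}
Let $R=r/t^{1/\Lambda}$. For $V_*$ we have
\[
t^{-1/\Lambda}(r-\Lambda t\lambda_\pm)=R+U\mp\alpha S .
\]
By \eqref{profile}, both functions on the right have derivative at least $\eta$. So $r-\Lambda t\lambda_->0$, and $r-\Lambda t\lambda_+$ has the sign of $R-R_s$ for a unique $R_s>0$. Along characteristics, $\Lambda t\,dR/dt=-(R+U\mp\alpha S)$. Therefore all $L_-$ characteristics issue from the axis, and so do the $L_+$ characteristics in $\{R<R_s\}$. The curve $R=R_s$ is an $L_+$ characteristic. On those in $\{R>R_s\}$, $R\downarrow R_s$ as $t\to\infty$.

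The solution $V_*$ extends smoothly to $\{t=0,\,r>0\}$, with $\sigma>0$. Indeed, $r^\beta(w,y)$ is a bounded function of $t/r^\Lambda$, and it solves an ordinary differential equation that is regular at $0$.

\begin{lemma}\label{selfsim}
The solution $V_*$ satisfies $u>0$, $y>0$, $y_t<0$ and $Q>0$ on $\{t\ge0,\,r>0\}$. Moreover, $Z>0$ for $0<R<R_s'$, for some $R_s'>R_s$.
\end{lemma}

\begin{proof}
{\bf Step 1. The interior.} All signs depend only on $R$, and $R$ increases along $L_\pm$ in $\{R<R_s\}$. Near the axis, $P,Q,y>0$ and $w_t,y_t<0$. Let $R_1\le R_s$ be maximal with $P,Q,y>0$ on $(0,R_1)$. By \eqref{lin}, $w_t,y_t<0$ there. Since $(r^2\rho u)_r=-r^2\rho_t$, we get $u>0$ on $(0,R_1]$. Then $L_-y>0$ gives $y>0$ on $(0,R_1]$. From $Y=0$ and $y_t\le0$ we get $\qq\ge-\beta y$. Lemma \ref{barrier} now gives $Z>0$ on $(0,R_1)$, and $P,Q>0$ at $R_1$. Hence $R_1=R_s$.

If $Z$ vanished at $R_s$, it would vanish along an $L_+$ characteristic, contradicting Lemma \ref{barrier}(2). So $u,y,Z>0$ and $w_t<0$ on some interval $(0,R_s')$ with $R'_s>R_s$.

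{\bf Step 2. The Mach number at $R_s$.} Let $M=u/c$. From $X=0$ and \eqref{RI},
\[
(\Lambda t\lambda_+-r)w_t=c^2g(M),\qquad g(M)=2M-\beta(M+1)(M+\ell).
\]
Thus $g(M)$ has the sign of $R-R_s$ on $(0,R_s')$. The polynomial $g$ is concave, and \eqref{range} says precisely that $g(1)<0<g(\sqrt\ell)$. Since $M=0$ on the axis, the value $a=M(R_s)$ is the smaller root of $g$. Therefore
\begin{equation}\label{mach}
1<a<\sqrt\ell,\qquad \beta=\frac{2a}{(a+1)(a+\ell)},\qquad M>a\ \text{ on }(R_s,R_s').
\end{equation}

{\bf Step 3. The exterior.} We use a parabola as barrier, as is done for $\gamma=5/3$ in \cite{SWWZ}. Let $W=\Lambda tu/r$ and $\Sigma=\Lambda tc/r$, so that $W+\Sigma<1$ for $R>R_s$. With $'=d/d\log R$, the Euler equations are
\begin{align*}
(W-1)W'+\ell\Sigma\Sigma'&=\Lambda W-W^2-\ell\Sigma^2,\\
\alpha\Sigma W'+(W-1)\Sigma'&=\Sigma\big(\Lambda-(1+3\alpha)W\big).
\end{align*}
For $e=\Sigma^2/W$ they give $\big((1-W)^2-\Sigma^2\big)(\log e)'=-H(W,e)$, where
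\[
H(W,e)=(1+4\alpha)W^2-(1+6\alpha+\Lambda-2\alpha\Lambda-e)W+\Lambda-\ell\beta e .
\]
At $R_s$ we have $W_s=a/(1+a)$, $e_s=1/(a+a^2)$ and $H(W_s,e_s)=0$. With $b=a^2/\ell<1$, \eqref{mach} yields
\begin{align*}
(1+a)^2\big[\Lambda-\ell\beta e_s-(1+4\alpha)W_s^2\big]&=2a-1+\frac{2b(a+2)}{a+b}-4b\\
&\ge2a-1-\frac{2ab}{1+a}>0 .
\end{align*}
So the product of the roots of $H(\cdot,e_s)$ exceeds $W_s^2$. Hence $H(W,e_s)>0$ for $0\le W<W_s$.

Just beyond $R_s$ we have $e=(W+\Sigma)/(M+M^2)<e_s$. While $0<e<e_s$, we have $W>\Sigma^2/e_s>0$. At a first point with $e=e_s$, the inequality $W+\Sigma<1$ forces $W<W_s$. Then $e'<0$, which is impossible. Thus $0<e<e_s$ for all $R>R_s$, and $u>0$ for $t>0$. If $u(0,r)=0$, then $u_t(0,r)=\ell\beta c^2/r$, so $e\to\Lambda/(\ell\beta)$ as $t\to0$. This limit exceeds $e_s$ because $H(0,e_s)>0$. Hence $u(0,r)>0$ as well.

Now $L_-y>0$ gives $y>0$ everywhere. From $Y=0$, $y<\ell c$ and $\ell\beta<2$,
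\[
(r-\Lambda t\lambda_-)y_t=\beta y\lambda_--2cu<(\ell\beta-2)cu<0 .
\]
Thus $y_t<0$ and $\qq\ge-\beta y$, and $Q>0$ by Lemma \ref{barrier}.
\end{proof}

\subsection{The sideways problem}

\begin{proposition}\label{global}
There are $T_2,r_1>0$ and a smooth radial Euler solution on $([0,\infty)\times\R^3)\setminus\{(0,0)\}$, with $\sigma>0$, which equals $V_*$ near $(0,0)$ and equals $(\ell,0)$ for $r\le t-T_2$. For $r\ge r_1$ it satisfies
\[
u\ge0,\qquad w_t\le0,\qquad y_t\le0,\qquad Z\ge0,\qquad \pp|_{t=0}=-\beta\Phi|_{t=0}.
\]
\end{proposition}

\begin{proof}
Write $r=\Gamma_s(t)$ for the $L_+$ characteristic from $(0,s)$. For $V_*$, Lemma \ref{selfsim} provides $t_1>0$ such that $Z>0$ on $\{t=t_1,\ 0<r\le\Gamma_1(t_1)\}$. Let $\mathcal C$ be the $L_-$ characteristic through $(2t_1,\Gamma_1(2t_1))$. It issues from the axis at some time $T_1$. Put $T_2=T_1+5$.

Choose a smooth $f>0$ that equals $\sigma_*(t,0)$ for $t\le T_1+2$ and a constant $\sigma_\infty$ for $t\ge T_1+3$, with
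\begin{equation}\label{f}
f'\le0\le\Lambda tf'+\beta f .
\end{equation}
To do so, let $tf'/f$ increase from $-\beta/\Lambda$ to $0$. Let $\chi(r)$ be smooth and nondecreasing, equal to $0$ for $r\le1$ and to $1$ for $r\ge1+\epsilon_0$. The small number $\epsilon_0$ is fixed in Step 2. We solve \eqref{RI} with
\begin{equation}\label{BC}
w=y=f\ \text{ on }r=0,\qquad \pp=-\beta\big((1-\chi)w+\chi\Phi\big)\ \text{ on }t=0 .
\end{equation}

{\bf Step 1. Local theory.} Since $f>0$, the equations determine recursively a formal solution $\sigma=\sum\sigma_j(t)r^{2j}$, $u=\sum u_j(t)r^{2j+1}$ with $\sigma_0=f$. By Borel's lemma there is a smooth radial approximate solution whose error vanishes to infinite order on the axis. We take it equal to $V_*$ for $t\le T_1+1$ and constant for $t\ge T_1+4$.

Near the axis $\lambda_\pm\ne0$, so \eqref{RI} is a diagonal hyperbolic system with evolution variable $r$. Solve it from $r=r'$, with the approximate solution as data, and let $\tilde V$ be the correction. For small $r$, $\tilde V$ is supported in $T_1\le t\le T_2$. While $\|\tilde V\|_{H^2_t}$ is small, the energy method gives, for all $n\geq 2$ and all $j$,
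\[
\tfrac d{dr}\|\tilde V\|_{H^n_t}\le C_nr^{-1}\|\tilde V\|_{H^n_t}+C_{n,j}r^j .
\]
Taking $j>C_n$, we get $\|\tilde V\|_{H^n_t}\les_{n,j}r^{j+1}$ on $[r',r_0]$, with $r_0$ and the constants independent of $r'$. Let $r'\to0$ along a subsequence. The limit is an exact solution for $r\le r_0$. It is smooth on the axis because the correction is flat there. Together with $V_*$ and the constant state, this solves the problem for all $t\ge0$ and $m\le m_0$, for some $m_0>0$.

To go further we use the coordinates $(t,m)$, in which $L_\pm=\pm\partial_t+\rho cr^2\partial_m$. We adjoin the equation $r_m=1/(\rho r^2)$. The constraint $r_t=u$ propagates, since $\partial_m(r^2(r_t-u))=0$. We obtain a diagonal hyperbolic system for $(w,y,r)$ on $\{t\ge0\}$, with evolution variable $m$. Only $w$ enters through $t=0$, and \eqref{BC} is an ordinary differential equation for its boundary value. The usual iteration along characteristics (cf.\ \cite{LY}) continues the smooth solution while $r,\sigma,\dd$ stay bounded away from zero and $r,w,y,w_r,y_r$ stay bounded.

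By uniqueness, the solution is $V_*$ in the part of $\{r\le\Gamma_1(t)\}$ below $\mathcal C$. It is $(\sigma_\infty,0)$ for $r\le\alpha\sigma_\infty(t-T_2)$. So only a compact range of $t$ matters when $m$ is bounded. All estimates below refer to the set $\{m<m_1\}$ on which the solution has been constructed.

{\bf Step 2. The transition layer.} Consider the region between $\Gamma_1$ and $\Gamma_{1+\epsilon_0}$, above $t=0$ and below the continuation of $\mathcal C$. We claim that for small $\epsilon_0$ the solution is bounded in $C^1$ there, and
\begin{equation}\label{layer}
u,\ y,\ Q,\ -y_t\ge c_0,\qquad X,Y\ge0,\qquad Z>0\ \text{ on }t=t_1 .
\end{equation}
Assume as a bootstrap hypothesis that $|w_r|+|y_r|\le C_1$, and that $(w,y,r)$ is close to its value on $\Gamma_1$ at the same time. Implicit constants may depend on $C_1$ for now. The layer has width $O(\epsilon_0)$, so the distance just mentioned is in fact $O(\epsilon_0)$. The $L_-$ characteristics enter through $\Gamma_1$, where $Y=0$, and cross the layer in time $O(\epsilon_0)$. In particular, $\mathcal C$ crosses it after time $t_1$.

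By \eqref{BC}, $X(0,s)=\beta\chi(s)(w-\Phi)\sim\chi(s)$. Let $X^*(s)$ be the supremum of $|X|$ between $\Gamma_1$ and $\Gamma_s$. In that set, \eqref{lin} and the monotonicity of $\chi$ give
\[
|Y|\les\epsilon_0X^*(s),\qquad X^*(s)\les\chi(s)+\epsilon_0X^*(s).
\]
Hence on $\Gamma_s$ we have $|Y|\les\epsilon_0\chi(s)$ and $X\ge(c_0-C\epsilon_0)\chi(s)\ge0$.

Both factors $r-\Lambda t\lambda_\pm$ in \eqref{XY} are positive on the compact arc of $\Gamma_1$ under consideration. Therefore
\[
y_r=\partial_ry_*+O(\epsilon_0),\qquad w_r\ge\partial_rw_*-C\epsilon_0,
\]
where the starred functions are evaluated at $(t,\Gamma_1(t))$. Lemma \ref{selfsim} and the choice of $t_1$ now give all of \eqref{layer} except $Y\ge0$. That inequality follows from \eqref{lin}, as $QX\ge0$.

For small $\epsilon_0$, the bounds just found for $|y_r|$ and $-w_r$ do not depend on $C_1$. By \eqref{peq}, $L_+\pp\le C(1+|\pp|)$ with $C$ independent of $C_1$, which bounds $w_r$ from above. We choose $C_1$ large and then $\epsilon_0$ small. This closes the bootstrap.

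{\bf Step 3. The remaining region.} Let $\Omega=\{t\ge t_1\}\cup\{t\le t_1,\ r\ge\Gamma_{1+\epsilon_0}(t)\}$. We propagate the conditions
\begin{equation}\label{boot}
P,Q,y>0\ \text{ in }\Omega\cap\{r>0\},\qquad u>0\ \text{ on }\Omega\cap\{t=0\}.
\end{equation}
They hold near the axis. By \eqref{layer} and \eqref{BC} they also hold at the corner $(0,1+\epsilon_0)$. Every other point of $\Omega$ with $r>0$ is a limit of points of $\Omega$ with smaller mass. Suppose that \eqref{boot} holds for $m<m_1$.

The $L_+$ characteristics enter $\Omega$ through the axis, through the segment $\{t=t_1,\ r\le\Gamma_{1+\epsilon_0}(t_1)\}$, and through $\{t=0\}$. On each of these, $X\ge0$, $Z\ge0$ and $w_t\le0$. On the axis this is \eqref{f}. On the segment it follows from the choice of $t_1$, \eqref{layer} and Lemma \ref{barrier}(1). On $t=0$ we have $X=\beta(w-\Phi)$ and $Z=(1-\beta)\Phi$, and Lemma \ref{barrier}(1) applies again. The $L_-$ characteristics enter through the axis and through $\Gamma_{1+\epsilon_0}$, and there $Y\ge0$ and $y_t\le0$. The maximum principle gives
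\[
w_t,\ y_t\le0\le X,\ Y\qquad\text{in }\Omega .
\]

It follows that $(r^2\rho u)_r\ge0$. So $u\ge0$ in $\Omega$, and $r^2\rho u\ge c_0$ on $\Omega\cap\{t=0\}$. By \eqref{RI}, $w$ decreases along $L_+$ and $y$ increases along $L_-$. Also $w(0,r)$ decreases in $r$. Hence $c_0\le y\le w\le C$, uniformly in $m_1$. Next,
\[
\qq=Y-\Lambda ty_t-\beta y\ge-\beta y .
\]
Lemma \ref{barrier} now gives $Z\ge0$ and $rP,rQ\ge c_0$. In particular, $\pp$ and $\qq$ are bounded below. By \eqref{ric}, $rL_\pm\zeta_\pm\le C$, so they are also bounded above for $m_0\le m<m_1$.

The solution and \eqref{boot} therefore extend beyond any finite $m_1$. As $\rho\sim1$ in $\Omega$, the solution covers the whole quadrant. Finally, the rescaling $\varsigma^\beta V(\varsigma^\Lambda t,\varsigma x)$ fixes $V_*$ and preserves the asserted properties. We use it to make $\sigma_\infty=\ell$.
\end{proof}

\subsection{Decay estimates}

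\begin{lemma}\label{decay}
There is $\delta_1\in(0,1)$ such that the solution of Proposition \ref{global} satisfies, for large $r$ and all $t\ge0$,
\[
|w-\ell|+|y-\ell|+|\qq|\les r^{-\delta_1},\qquad -Cr^{-\delta_1}\le\zeta_+\le\frac C{\log r}.
\]
\end{lemma}

\begin{proof}
Let $r\ge r_1$ and $\omega(r)=w(0,r)-\ell$. Monotonicity in $t$ gives $\ell\le y\le w\le\ell+\omega$. Hence $0\le u\le\sigma-\ell$ and $\omega\le2(\sigma(0,r)-\ell)$. The boundary condition shows that $\omega$ is nonincreasing and $u(0,r)\les-r\omega'(r)$. Set
\[
I_1(r)=\frac12\int_0^\infty\big(u^2+\alpha(\sigma^2-\ell^2)\big)dt,\qquad I_2(r)=r^2\int_0^\infty\rho u\,dt .
\]
Then $0\le I_2\les r^2I_1$, and the Euler equations give
\[
I_1'=u(0,r)\les-r\omega',\qquad I_2'=r^2(\rho(0,r)-1)\gtrsim r^2\omega .
\]
Let $I_3=1+\int_{r_1}^r\omega$. For $r\ge2r_1$, integration by parts yields
\[
r\omega\les r^{-2}I_2\les I_1\les1+\int_{r_1}^r(-s\omega')\,ds=I_3+r_1\omega(r_1)-r\omega .
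\]
Thus $I=I_3+r_1\omega(r_1)$ satisfies $rI'\le C(I-rI')$, that is, $rI'\le(1-\delta_1)I$ with $\delta_1=1/(1+C)$. Consequently $\omega=I'\les r^{-\delta_1}$.

In particular, $\lambda_\pm\to\pm1$ as $r\to\infty$. The $L_-$ characteristic through a point with large $r>t-T_2$ leaves the constant region at a radius at least $r/3$. Along it, $|rL_-\zeta_-|\les\zeta_-^2+r^{-\delta_1}$. So $|\zeta_-|$, and hence $|\qq|$, is $O(r^{-\delta_1})$.

The lower bound for $\zeta_+$ follows from $Z\ge0$. Along $L_+$ we have
\[
d\zeta_+/d\log r\le-c_0\zeta_+^2+Cr^{-\delta_1}.
\]
If the characteristic through $(t,r)$ starts on $t=0$ at a radius at least $\sqrt r$, this gives $\zeta_+\les r^{-\delta_1/2}$. Otherwise we use the inequality between the radii $\sqrt r$ and $r$. Whatever the starting value, it gives $\zeta_+\le C/\log r+Cr^{-\delta_1/4}$.
\end{proof}

\subsection{Proof of Proposition \ref{euler}}
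Constants in this subsection do not depend on $T$.

{\bf Step 1. Reflection.} We keep the solution of Proposition \ref{global} for $r\le T/2$. In the rectangle $\{0\le t\le T,\ T/2\le r\le20T\}$ we solve \eqref{RI} again, with evolution variable $r$. We use the old values of $(w,y)$ on $r=T/2$, the old values of $w$ on $t=0$, and the condition $y=w$ on $t=T$. The old solution satisfies these conditions for $r\le T-T_2$, so they are compatible to all orders.

Rescale $(t,r)$ by $T$. The rectangle is then fixed, and by Lemma \ref{decay} the data differ from $(\ell,\ell)$ by $O(T^{-\delta_1})$ in $C^0$ and $O(1/\log T)$ in $C^1$. Along characteristics, $(w-\ell,y-\ell)$ and its first derivatives obey linear differential inequalities as long as they are small. Gronwall's lemma thus gives a smooth solution in the whole rectangle, with the same bounds. It joins the old one smoothly. For the resulting solution $u(T,\cdot)=0$. With $\zeta=\zeta_+$ and a fixed large $r_2$, we have on $\{0\le t\le T,\ r_2\le r\le20T\}$
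\begin{equation}\label{small}
|w-\ell|+|y-\ell|\les r^{-\delta_1},\quad |\pp|+|\qq|+|\zeta|\les\frac1{\log r},\quad |\qq|\les\mathsf e,\quad \zeta\ge-C\mathsf e .
\end{equation}
Here $\mathsf e=r^{-\delta_1}+1_{r\ge T/2}$, so that $\int_{r_2}^{20T}\mathsf e\,dr/r\les1$.

{\bf Step 2. The outgoing wave.} Label the $L_+$ characteristics by their radius $s$ at time $t_2=T_2+r_2$. The solution is constant on those with $s\le r_2$. Let $J=\partial r/\partial s$. Since $r\partial_r\lambda_+=A\zeta+O(\mathsf e)$, \eqref{ric} and \eqref{small} give
\begin{align*}
rL_+\log J&=A\zeta+O(\mathsf e),\\
rL_+(J\zeta)&=O(\mathsf e)J\zeta+O(Jr^{-\delta_1}),\\
rL_+(\partial_s\zeta)&=\big(-2A\zeta+O(\mathsf e)\big)\partial_s\zeta+O(J/r).
\end{align*}
We integrate from $t=0$ when $s$ is large, and from $t=t_2$ otherwise. At the starting point $r\sim s$, $J\sim1$, $|\zeta|\les s^{-\delta_1}$ and $|\partial_s\zeta|\les s^{-1}$. For large $s$ this holds because $\pp(0,r)$ is the function $-\beta\Phi$ of the old solution. The first equation and \eqref{small} yield $1\les J\les(r/s)^{\delta_1/2}$. The other two then yield, at $t=T$,
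\begin{equation}\label{wave}
J\gtrsim1,\qquad |\zeta|\les\frac1{\log T},\qquad |\zeta|+J|\zeta|\les s^{-\delta_1},\qquad |\partial_s\zeta|\les s^{-1}.
\end{equation}

{\bf Step 3. Cutoff and critical norm.} Let $\Theta(\sigma)=\int_\ell^\sigma s^{1-k}ds$ and $b=\Theta(\sigma(T,\cdot))$. As $u(T)=0$, we have $rb_r=\zeta$. Take a smooth $\chi_0$ that equals $1$ on $[0,10]$ and $0$ on $[11,\infty)$. Put $\chi_T=\chi_0(r/T)$ and $b_0=\chi_Tb$. With a dyadic partition of unity $(\phi_j)_{j\ge0}$ in $s$,
\[
\nabla b_0=b\nabla\chi_T+\sum_{2^j\les T}F_j,\qquad F_j=\chi_T\,\phi_j(s)\,\zeta\,\frac x{r^2}.
\]
Every term is supported where $r\sim T$. By \eqref{wave},
\begin{align*}
\|F_j\|_{L^2}^2&\les\int_{s\sim2^j}\zeta^2J\,ds\les\frac{2^{j(1-\delta_1)}}{\log T},\\
\|\nabla F_j\|_{L^2}^2&\les\int_{s\sim2^j}\Big(\frac{|\partial_s(\phi_j\zeta)|^2}J+\frac{\zeta^2J}{T^2}\Big)ds\les2^{-j}.
\end{align*}
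Also $\|b\nabla\chi_T\|_{L^2}\les T^{1/2-\delta_1}$ and $\|\nabla(b\nabla\chi_T)\|_{L^2}\les T^{-1/2}$. Applying \eqref{interp} to each term,
\[
\|b_0\|_{\dot B^{3/2}_{2,1}}\les T^{-\delta_1/2}+\sum_{j\ge0}\frac{2^{-j\delta_1/4}}{(\log T)^{1/4}}\les(\log T)^{-1/4}.
\]
By the composition estimate, the state $(\Theta^{-1}(b_0),0)$ has the density bound in (3).

It remains to solve backwards from this state in $\{r\ge5T+2(T-t),\ 0\le t\le T\}$. After rescaling by $T$, the data are $C^1$-close to the constant, so a smooth solution exists. It agrees with the previous one for $r\le10T-2(T-t)$, and it equals $(\ell,0)$ for $r\ge13T$. We glue the two solutions and restore the original direction of time. \qed

\section{A priori estimates for the viscous perturbation}

Fix $T>1$ and $\bar V$ as in Proposition \ref{euler}. Constants may now depend on $\bar V$, but not on $\nu$. If $V=\bar V+v$ solves \eqref{NS}, then
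\begin{equation}\label{pert}
\partial_tv+B(\bar V,v)+B(v,\bar V)=\mathcal F:=-B(v,v)+(0,\nu\rho^{-1}\Delta u).
\end{equation}
The local time and length scales are
\[
h=\frac{h_1}{1+h_1},\quad h_1=(|t|^{2/\Lambda}+|x|^2)^{\Lambda/2},\qquad \rr=h^{1/\Lambda}.
\]
For $-1\le t<0$, \eqref{profile} and Proposition \ref{euler} give
\begin{equation}\label{scales}
|t|\les h\le1,\quad |\partial_th|\les1,\quad |\nabla^jh|\les h\rr^{-j},\quad \bar\sigma\sim\rr^{-\beta},\quad |\nabla^j\bar V|\les\rr^{-\beta-j}.
\end{equation}
In particular, $|\nabla\bar V|\les1/h$ and $|\bar V||\nabla h|\les1$. Away from the origin $\nabla\bar V$ is bounded. So if $t_0$ is small, then for $-t_0\le t<0$ and all $x$,
\begin{equation}\label{rep}
\bar u_r-\alpha|\bar\sigma_r|\ge-\frac{1-\eta}{\Lambda|t|}.
\end{equation}
For an even integer $K=2n\ge6$, put
\[
|v|_j^2=\sum_{i\le j}\rr^{2i}|\nabla^iv|^2,\quad \varpi=\rr^{2\beta-\delta-3},\quad E=\int\varpi|v|_K^2\,dx,\quad D=\int\frac\varpi h|v|_K^2\,dx .
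\]
We also use the self-similar variables
\[
|t|=t_0e^{-\Lambda s},\qquad \cV(s,z)=\Lambda|t|^{\beta/\Lambda}v(t,|t|^{1/\Lambda}z),\qquad z\in\mathbb B=\{|z|<R_0\}.
\]
The set $\{|x|\le R_0|t|^{1/\Lambda}\}$ is called the \emph{core}. The parameters are chosen in the order $R_0$, $K$, $t_0$. We take $t_0$ so small that $\bar V=V_*$ in the core for $t\geq -t_0$.

\subsection{Estimates for the weighted energy}

\begin{proposition}\label{energy}
Let $R_0>R_s$ and $K$ be large, and $t_0$ small. Let $v$ be a radial $H^\infty$ solution of \eqref{pert} on $[-t_0,t]$. If $\nu$ and $\sup E$ are small enough, then
\[
E(t)\les E(-t_0)+\nu^2+\int_0^se^{\delta s'}\|\cV(s')\|_{L^2(\mathbb B)}^2\,ds' .
\]
\end{proposition}

\begin{proof}
Cover $\R^3$, with bounded overlap, by balls of radius $\sim\rr$ on which $\rr$ is essentially constant. Sobolev's inequality on these balls gives
\begin{equation}\label{sob}
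|v|_{K-2}\les E^{1/2}\rr^{\delta/2-\beta}.
\end{equation}
For any fixed power $\omega$ of $\rr$, interior elliptic estimates and interpolation on the same balls give
\begin{equation}\label{ell}
\begin{aligned}
\int\omega|v|_K^2&\les\int\omega\big(|v|^2+\rr^{2K}|\Delta^nv|^2\big),\\
\int\omega|v|_{K-1}^2&\le\epsilon\int\omega|v|_K^2+C_\epsilon\int\omega|v|^2 .
\end{aligned}
\end{equation}
We integrate by parts with the identity
\begin{equation}\label{sym}
2B(V,v)\cdot v=\Div\big(u|v|^2+2\alpha\sigma v_\sigma v_u\big)-|v|^2\Div u-2\alpha v_\sigma v_u\cdot\nabla\sigma .
\end{equation}
In Steps 1 and 2 we omit the contribution of $\mathcal F$. It is estimated in Step 3.

{\bf Step 1. Order zero.} Let $E_0=\int\varpi e^{A_0|t|/h}|v|^2$. By \eqref{scales} and \eqref{sym},
\[
E_0'\le\int\Big(-A_0+C_0A_0\frac{|t|}h+C_0\Big)\frac\varpi h\,e^{A_0|t|/h}|v|^2,
\]
with $C_0$ independent of $A_0$ and $K$. Take $A_0=2C_0+2$. If $R_0$ is large and $t_0$ is small, then $C_0|t|/h\le1/2$ outside the core. Hence
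\begin{equation}\label{E0}
E_0'\le-\int\frac\varpi h|v|^2+C|t|^{-1-\delta/\Lambda}\|\cV\|_{L^2(\mathbb B)}^2 .
\end{equation}

{\bf Step 2. Order $K$.} For any function $g$,
\[
\partial_i\bar u_j\,\partial_i\partial_jg=\bar u_r\Delta g+\frac{\bar u/r-\bar u_r}{r^2}\big(2x\cdot\nabla g+\Delta_{S^2}g\big).
\]
The coefficient of the last term is smooth. The operator $\Delta_{S^2}$ is $0$ on radial scalars and $-2$ on the components of radial vector fields. For a radial scalar $g$ and a radial vector field $\mathbf g$ we also have
\[
(\nabla\bar\sigma\cdot\nabla)\nabla g=\nabla\bar\sigma\,\Delta g-2(\bar\sigma_r/r)\nabla g,\qquad \nabla\Div\mathbf g=\Delta\mathbf g .
\]
Writing $v_n=\Delta^nv$, the Leibniz rule therefore gives
\begin{equation}\label{comm}
\Delta^n\big(B(\bar V,v)+B(v,\bar V)\big)=B(\bar V,v_n)+B(v_n,\bar V)+K\mathcal Mv_n+O\Big(\frac{|v|_{K-1}}{h\rr^K}\Big),
\end{equation}
where $\mathcal Mv=\bar u_rv+\alpha(\nabla\bar\sigma\cdot v_u,\ v_\sigma\nabla\bar\sigma)$. Note that $\mathcal Mv\cdot v\ge(\bar u_r-\alpha|\bar\sigma_r|)|v|^2$.

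Let $\tau=|t|+\theta h$, $N_0=(2K+2\beta-\delta-3)/\Lambda$ and $E_1=\int\tau^{N_0}|v_n|^2$. For fixed $\theta\in(0,1)$ we have $\tau^{N_0}\sim\varpi\rr^{2K}$. By \eqref{scales}, \eqref{rep}, \eqref{sym} and \eqref{comm},
\begin{align*}
E_1'\le{}&\Big[-N_0(1-C_0\theta)+2K\Big(\frac{1-\eta}\Lambda+C_0\theta\Big)+C_0\Big]\int\tau^{N_0-1}|v_n|^2\\
&+C\int\frac\varpi h|v|_{K-1}|v|_K ,
\end{align*}
with $C_0$ independent of $\theta$ and $K$. We fix $\theta$ small and then $K$ large, so that the bracket is at most $-1$. By \eqref{ell},
\begin{equation}\label{E1}
E_1'\le-c_0D+C\int\frac\varpi h|v|^2 .
\end{equation}

{\bf Step 3. Nonlinear and viscous terms.} By \eqref{sob}, $\sigma\sim\rr^{-\beta}$. Hence $\rho^{-1}\sim\rr^{\ell\beta}=\rr^{2+\delta}/h$. The chain rule gives $|\nabla^i\rho^{-1}|\les\rr^{\ell\beta-i}$ for $i\le K-2$. For $i=K-1,K$ the same bound holds with the extra factor $1+\rr^\beta|v|_K$. Let $\bar u$ be supported in $\{r\le r_3\}$, and set
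\[
\mathcal G=h^{-1}\big((E^{1/2}+\nu)|v|_K+\nu\rr^{\delta-\beta}1_{r\le r_3}\big).
\]
Then $|\mathcal F|\les\mathcal G$, and
\[
\Delta^n\mathcal F=-B(v,v_n)+\nu\big(0,\ \rho^{-1}\Delta(v_n)_u+K\nabla\rho^{-1}\cdot\nabla(v_n)_u\big)+O(\rr^{-K}\mathcal G).
\]
Indeed, each remaining product has at most one factor with more than $K-2$ derivatives of $v$, and \eqref{sob} applies to the others.

By \eqref{sym} and \eqref{sob}, the term $B(v,v_n)$ contributes $O(E^{1/2}D)$ to $E_1'$. After integration by parts, the two displayed viscous terms contribute at most
\[
\nu\int\tau^{N_0}\rho^{-1}\big(-2|\nabla(v_n)_u|^2+C\rr^{-1}|\nabla(v_n)_u||v_n|\big)\le C\nu D .
\]
All other terms, in $E_0'$ as well as $E_1'$, are bounded by
\[
C\int\varpi\,\mathcal G|v|_K\le(CE^{1/2}+C\nu+\epsilon)D+C_\epsilon\nu^2\int_{r\le r_3}\rr^{\delta-3-\Lambda}dx .
\]
The last integral is $O(|t|^{\delta/\Lambda-1})$, which is integrable in time.

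Add \eqref{E1} to a large multiple $C_2$ of \eqref{E0}, and absorb the small multiples of $D$. Since $E_1+C_2E_0\sim E$ and $dt/|t|=\Lambda\,ds$, integration in time proves the proposition.
\end{proof}

\subsection{Estimates for the linearized flow in the core}
With $\cV_*=(S,U)$, equation \eqref{pert} becomes, in $\mathbb B$,
\begin{equation}\label{core}
\partial_s\cV=\bL\cV+\mathcal N,\qquad \bL\cV=-\beta\cV-z\cdot\nabla\cV-B(\cV_*,\cV)-B(\cV,\cV_*),
\end{equation}
where $\mathcal N=\Lambda^2|t|^{1+\beta/\Lambda}\mathcal F$. Let $\cH$ be the space of radial pairs in $H^{K-2}(\mathbb B)$. By scaling, $\|\cV\|_{H^K(\mathbb B)}\les E^{1/2}e^{-\delta s/2}$. For small $E$ it follows that
\begin{equation}\label{N}
\|\mathcal N\|_\cH\les(E+\nu)e^{-\delta s}.
\end{equation}
Since $R_0>R_s$, we have $R_0+U-\alpha S>0$ on $\partial\mathbb B$. So every characteristic of the symmetric hyperbolic system \eqref{core} leaves $\mathbb B$, and no boundary condition is needed. Its linear part defines a strongly continuous semigroup $e^{s\bL}$ on $\cH$.

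\begin{proposition}\label{split}
If $K$ is large, there are $\kappa\in(\delta/2,\delta)$, a finite-rank projection $\Pi$ on $\cH$ that commutes with $e^{s\bL}$, and a Euclidean norm on $\Pi\cH$, such that
\[
\|e^{s\bL}(1-\Pi)\|_{\cH\to\cH}\les e^{-\kappa s},\qquad \langle(\bL+\kappa)b,b\rangle\ge c_0|b|^2\quad(b\in\Pi\cH).
\]
\end{proposition}

\begin{proof}
Let $\cV=e^{s\bL}\cV_0$ and $\cV'=\Delta^{n-1}\cV$. For radial pairs, $\|\cV'\|_{L^2}+\|\cV\|_{L^2}$ is an equivalent norm on $\cH$. This follows from interior regularity and, near $\partial\mathbb B$, from one-dimensional interpolation. We use \eqref{sym}, the computation behind \eqref{comm}, and \eqref{profile}. The boundary term has the favourable sign, and we obtain
\[
\tfrac12\tfrac d{ds}\|\cV'\|_{L^2}^2\le\big(C_0-(K-2)\eta\big)\|\cV'\|_{L^2}^2+C\|\cV\|_{H^{K-3}}\|\cV'\|_{L^2},
\]
with $C_0$ independent of $K$. Also $\|\cV\|_{L^2}\le e^{Cs}\|\cV_0\|_{L^2}$. For large $K$, interpolation gives
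\[
\|e^{s\bL}\cV_0\|_\cH\le Ce^{-\delta s}\|\cV_0\|_\cH+Ce^{Cs}\|\cV_0\|_{L^2}.
\]
The embedding $\cH\subset L^2(\mathbb B)$ is compact. By Hennion's theorem \cite{He}, this inequality implies that the essential spectral radius of $e^\bL$ is at most $e^{-\delta}$.

Choose $\kappa\in(\delta/2,\delta)$ so that the circle of radius $e^{-\kappa}$ misses the spectrum of $e^\bL$. Let $\Pi$ be the Riesz projection for the exterior of this circle. It has finite rank, and the first bound holds. On $\Pi\cH$ the matrix $\bL+\kappa$ has only eigenvalues with positive real part. A Lyapunov inner product gives the second bound.
\end{proof}

\subsection{Reaching the unstable modes from rest}
For radial $\psi\in C_c^\infty(\R^3)$, let $v^\psi$ solve \eqref{pert} with $\mathcal F$ replaced by $0$ and with $v^\psi(-T)=(\psi,0)$. Let $\cV^\psi\in\cH$ be its self-similar rescaling at time $-t_0$.

\begin{proposition}\label{control}
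If $t_0$ is small, there is a linear map $b\mapsto\psi_b$ on $\Pi\cH$ with $\Pi\cV^{\psi_b}=b$.
\end{proposition}

\begin{proof}
Smooth pairs are dense in $\cH$, and $\Pi$ has finite rank. So it suffices to show that every smooth radial pair on $\overline{\mathbb B}$ is of the form $\cV^\psi$. Extend such a pair and solve the linear equation backwards from $-t_0$ to $-T$. Call the result $v^1$.

Fix $\epsilon>0$, independent of $t_0$, such that $\bar V=(\ell,0)$ for $r+|t+T|\le10\epsilon$. Let $v^2$ solve the acoustic system $\partial_tv+B((\ell,0),v)=0$. Its data at time $-T$ are $v^1(-T)$ times a radial cutoff that equals $1$ for $r\le2\epsilon$ and $0$ for $r\ge3\epsilon$. Each component of $v^2$ solves the three-dimensional wave equation. By Huygens' principle, $v^2=0$ for $r\le\epsilon$ and $t\ge-T+4\epsilon$. Hence $v=v^1-v^2$ solves the linear equation in the cylinder $\{r\le\epsilon\}$. There it vanishes for $t\le-T+\epsilon$ and equals $v^1$ for $t\ge-T+4\epsilon$.

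The variables $\dot w=v_\sigma+v_u$ and $\dot y=v_\sigma-v_u$ satisfy \eqref{lin} with background $\bar V$. Starting from a particle path inside the cylinder, we continue them in the mass variable with the boundary conditions
\[
\dot w=\dot y\ \text{ on }t=-T,\qquad \dot y=\dot y^1\ \text{ on }t=-t_0 .
\]
This linear problem is compatible to all orders, so it has a smooth solution for all $m$. We obtain a smooth solution $v$ on $[-T,-t_0]\times\R^3$ with $v_u(-T)=0$.

By uniqueness, $v=v^1$ between the axis and the $L_+$ characteristic from $(-T+4\epsilon,0)$. The mass enclosed by this characteristic increases with time. The mass of the core at time $-t_0$ is $O(t_0^{(3-\ell\beta)/\Lambda})$, which tends to $0$ with $t_0$. So for small $t_0$ we have $v=v^1$ in the core at time $-t_0$. Finally, cut off $v_\sigma(-T)$ at a large radius. By finite speed of propagation this does not affect the core.
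\end{proof}

\section{Proof of Theorem \ref{main}}

Fix a large $T$, and then $\bar V,R_0,K,t_0$ as above. Let $\nu>0$ be small. For $b\in\Pi\cH$ with $|b|\le\sqrt\nu$, let $V=\bar V+v$ solve \eqref{NS} with
\[
V(-T)=\big(\bar\sigma(-T)+\psi_b,\ 0\big).
\]

On $[-T,-t_0]$ the background is smooth. The computation in Proposition \ref{energy}, without weights, bounds the growth rate of the squared $H^K$ energy by $C(\|v\|_{H^K}^2+\nu^2)$, as long as $\|v\|_{H^K}$ is small. So the solution exists on this interval and $\|v\|_{H^K}\les\sqrt\nu$. The difference $v-v^{\psi_b}$ has zero data and solves the linear equation with a source of size $O(\nu)$ in $H^{K-2}$. Therefore
\begin{equation}\label{start}
E(-t_0)\les\nu,\qquad \Pi\cV(0)=b+O(\nu).
\end{equation}

Put $\mathbf b(s)=e^{\kappa s}\Pi\cV(s)$. Consider an interval $[0,s]$ on which $|\mathbf b|\le\sqrt\nu/2$, and assume that $E\le\sqrt\nu$ there. Since $\kappa<\delta$, Duhamel's formula, \eqref{N} and Proposition \ref{split} give
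\[
\|\cV(s)\|_\cH\les\sqrt\nu\,e^{-\kappa s}.
\]
Since $2\kappa>\delta$, Proposition \ref{energy} then gives
\begin{equation}\label{final}
E\le C\nu .
\end{equation}
For small $\nu$ this improves the assumption. In view of \eqref{sob}, the solution thus exists and satisfies \eqref{final} for as long as $|\mathbf b|\le\sqrt\nu/2$.

Suppose that the exit time
\[
s_*(b)=\inf\{s\ge0:\ |\mathbf b(s)|\ge\sqrt\nu/2\}
\]
is finite for every $b$ in the ball $\{|b|\le\sqrt\nu\}$. If $|\mathbf b(s_*)|=\sqrt\nu/2$, then \eqref{N}, \eqref{final} and Proposition \ref{split} give, at $s=s_*$,
\[
\tfrac12\tfrac d{ds}|\mathbf b|^2\ge c_0|\mathbf b|^2-C\nu|\mathbf b|>0 .
\]
Otherwise $s_*=0$ and $|\mathbf b(0)|>\sqrt\nu/2$. In both cases $s_*$ is continuous at $b$. So $b\mapsto\mathbf b(s_*(b))$ is continuous and has no zero in the ball. On the boundary sphere, \eqref{start} shows that $s_*=0$ and that the map is $b+O(\nu)$. It therefore has degree one, which is a contradiction.

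Hence, for some $b$, the solution exists on $[-T,0)$ and satisfies \eqref{final} throughout. (If $\Pi=0$, this holds with $b=0$.) By \eqref{sob},
\[
|V-\bar V|\les\sqrt\nu\,\rr^{\delta/2-\beta}\qquad\text{for }-t_0\le t<0 .
\]
Together with \eqref{scales}, this bounds $\sigma$ from below and gives $\sigma(t,0)\sim|t|^{-\beta/\Lambda}$. Since $U\not\equiv0$, it also gives $\|u(t)\|_{L^\infty}\sim|t|^{-\beta/\Lambda}$.

Finally let $\varsigma=\nu/(2\mu+\lambda)$. By \eqref{scaling}, $V(\varsigma t-T,\varsigma x)$ solves \eqref{CNS} with the given viscosities. Its lifespan is $T_*=T/\varsigma$, and its data are
\[
u_0=0,\qquad a_0(x)=\rho(-T,\varsigma x)-1 .
\]
As $\nu\to0$, $\rho(-T)-1$ converges to $\bar\rho(-T)-1$ in $C_c^\infty$. The norm of $\dot B^{3/2}_{2,1}$ is invariant under dilations, up to an absolute constant. So for small $\nu$, Proposition \ref{euler} yields
\[
\|a_0\|_{\dot B^{3/2}_{2,1}}+\|a_0\|_{L^\infty}\le C(\log T)^{-1/4},\qquad
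\|a_0\|_{\dot H^N}+\|\nabla a_0\|_{W^{N-1,\infty}}\le C_{T,N}\,\varsigma^{1/2},
\]
where the first constant does not depend on $T$. We choose $T$ large and then $\nu$ small. The statement about $\X_p$ follows from the embedding $\dot B^{3/2}_{2,1}\subset\dot B^{3/p}_{p,1}$. \qed

\end{document}
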